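\documentclass{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pee}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\cnorm}[1]{\Vert #1 \Vert_{\mathrm{c}}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Stability of optimal order for the norm bound on the permanent,\\ and a derandomization of Gurvits's algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an $n\times n$ complex matrix of operator norm at most $1$, and put $\delta(A)=\sum_i(1-\max_j|a_{ij}|)$. We prove that $|\per(A)|\le e^{-\delta(A)/18}$. This establishes a conjecture of Berkowitz and Devlin, without the polynomial factor that the conjecture allows. We also prove a converse: every such $A$ has a small perturbation whose permanent has modulus at least $e^{-O(\delta(A))}$. Finally, we use the upper bound to obtain a deterministic algorithm that approximates the permanent of an arbitrary complex matrix to within $\varepsilon\norm{A}_2^n$, in time polynomial in the input length and $1/\varepsilon$. This answers a question of Aaronson and Hance.
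\end{abstract}

\section{Introduction}\label{sec:intro}

For an $n\times n$ complex matrix $A=(a_{ij})$, the \emph{permanent} and the \emph{operator norm} are
\[
\per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i,\sigma(i)}
\qquad\text{and}\qquad
\norm{A}_2=\max_{\norm{x}_2=1}\norm{Ax}_2 .
\]
The first is \#P-hard to compute \cite{valiant}, while the second is just the largest singular value. We call $A$ a \emph{contraction} if $\norm{A}_2\le1$. Permanents of contractions are transition amplitudes in linear optics, and the basic fact about their size is a theorem of Gurvits \cite{gurvits} (see also \cite{AH,BD}). Throughout, $\Pee$ is the group of matrices with exactly one nonzero entry in each row and each column, every such entry having modulus $1$.

\begin{theorem}[Gurvits]\label{thm:gurvits}
Every contraction $A$ satisfies $|\per(A)|\le1$, and equality holds exactly when $A\in\Pee$.
\end{theorem}

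Gurvits also gave a randomized algorithm that estimates $\per(A)$ to within $\varepsilon\norm{A}_2^n$ in time $O(n^2/\varepsilon^2)$. These results led to three questions. The first and third are due to Aaronson and Hance \cite{AH}, and the second to Aaronson and Nguyen \cite{AN}.

\paragraph*{Question A:} Does near equality in Theorem \ref{thm:gurvits} force $A$ to be near $\Pee$?

\paragraph*{Question B:} Which contractions have $|\per(A)|\ge n^{-O(1)}$?

\paragraph*{Question C:} Can Gurvits's algorithm be derandomized?

\paragraph*{}Aaronson and Nguyen treated Question B for stochastic matrices, and also studied a related problem for orthogonal matrices. For general matrices, the best results we know on Questions A and B are those of Berkowitz and Devlin \cite{BD}, which use the following parameters.

\paragraph*{Definition:} If $A$ has rows $r_1,\dots,r_n$, put $h_p=h_p(A)=\frac1n\sum_i\norm{r_i}_p$. The \emph{defect} of a contraction $A$ is
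\[
\delta(A)=n(1-h_\infty)=\sum_{i=1}^n\big(1-\norm{r_i}_\infty\big).
\]

A contraction has $0\le h_\infty\le h_2\le1$, and its defect vanishes exactly when it lies in $\Pee$. In this notation, Berkowitz and Devlin proved that
\begin{equation}\label{eq:BD}
|\per(A)|\le 2\exp\left[-\frac{\delta(A)^2}{10^5\,n}\right]\ \text{ over }\C,
\qquad
|\per(A)|\le (n+6)\exp\left[-\frac{\sqrt{\delta(A)}}{400}\right]\ \text{ over }\R .
\end{equation}
They conjectured \cite[Conjecture 1]{BD} that $|\per(A)|\le f(n)e^{-c\,\delta(A)}$ for all complex contractions, where $f$ is some polynomial and $c>0$ is some constant. Our main theorem proves this with $f=1$. We write $\norm{\cdot}_F$ for the Frobenius norm.

\begin{theorem}\label{thm:main}
If $A\in\C^{n\times n}$ and $T>0$ satisfy $\norm{A}_2\le T$, then
\begin{itemize}
\item[(i)] $|\per(A)|\le T^n\exp\Big[-\dfrac n2\Big(1-\frac{\sqrt\pi}{2}h_2/T-\big(1-\frac{\sqrt\pi}{2}\big)h_\infty/T\Big)\Big]$,
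\item[(ii)] $|\per(A)|\le T^n\exp\big[-n(1-h_\infty/T)/18\big]$,
\item[(iii)] $|\per(A)|\le T^n\exp\big[-\min_{P\in\Pee}\norm{A/T-P}_F^2/144\big]$.
\end{itemize}
\end{theorem}

Part (ii) implies both bounds in \eqref{eq:BD}. If $u\in[0,1]$ is the quantity in the large parentheses in (i), then (i) replaces the bound $2T^ne^{-3nu^2/100}$ of \cite[Theorem 2(i)]{BD} by $T^ne^{-nu/2}$. Part (iii) answers Question A with no dependence on the dimension.

In the setting of Question B, a contraction with $|\per(A)|\ge n^{-C}$ must have $\delta(A)\le18C\log n$. So all but $O(\log n)$ of its rows contain an entry of modulus at least $0.99$. The corresponding counts from \eqref{eq:BD} are $O(\sqrt{n\log n})$ over $\C$ and $O(\log^2n)$ over $\R$.

The constant $1/18$ is within a factor of $7$ of the best possible. Indeed, let $J$ be the $4\times4$ all-ones matrix. Then $I-J/2$ is orthogonal, its defect is $2$, and its permanent is $\sum_k\binom4k k!(-1/2)^k=1/2$. Direct sums of copies of it show that no constant above $(\log2)/2=0.346\ldots$ works, even with a polynomial factor in front.

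As observed in \cite{BD}, a small defect does not guarantee a large permanent, because of examples like $\mathrm{diag}(0,1,\dots,1)$. Our second result shows that every such example is destroyed by a small perturbation.

\begin{theorem}\label{thm:converse}
For each $\eta\in(0,1)$ there is a constant $C_\eta$, independent of $n$, such that every contraction $A$ satisfies
\[
e^{-C_\eta\delta(A)}\ \le\ \max_{P\in\Pee,\ 0\le s\le\eta}\big|\per\big((1-s)A+sP\big)\big|\ \le\ e^{-(1-\eta)\delta(A)/18}.
\]
\end{theorem}

Thus, up to such perturbations, the answer to Question B is exactly the class of contractions with $\delta(A)=O(\log n)$. To handle the unperturbed matrix, Berkowitz and Devlin asked for a deterministic polynomial-time test that separates $|\per(A)|<n^{-100}$ from $|\per(A)|>n^{-10}$ when $\norm{A}_2=1$ \cite[Problem B$'$]{BD}. Our third result provides such a test, and more generally answers Question C.

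\begin{theorem}\label{thm:algorithm}
There is a deterministic algorithm which, given an $n\times n$ matrix $A$ over $\Q(\ii)$ and a rational $\varepsilon\in(0,1)$, outputs a number within $\varepsilon\norm{A}_2^n$ of $\per(A)$. Its running time is polynomial in $1/\varepsilon$ and the bit length of the input.
\end{theorem}

Aaronson and Hance \cite{AH} proved this for matrices with nonnegative entries. Other work on approximating the permanent aims at multiplicative error on restricted classes, such as nonnegative matrices \cite{DJ,KLM}, matrices with entries near $1$ \cite{barvinok}, and diagonally dominant matrices (see \cite{mann}). For additive error and arbitrary matrices, we know of no earlier deterministic polynomial-time algorithm. The degree of our polynomial is very large, so Theorem \ref{thm:algorithm} is of theoretical interest only.

\subsection*{Structure of paper}
Section \ref{sec:setup} recalls Glynn's formula and puts a matrix of small defect into a convenient form. Section \ref{sec:main} proves Theorem \ref{thm:main}. The random variable studied there and the estimate of its mean come from \cite{BD}. The new point is that this variable controls its own gradient. Section \ref{sec:converse} bounds the permanent on a complex neighbourhood of the segment from $I$ to $A$ and deduces Theorem \ref{thm:converse}. Section \ref{sec:algorithm} proves Theorem \ref{thm:algorithm}, whose main additional ingredient is a bound on the coefficients of MacMahon's generating function. Section \ref{sec:conclusion} lists what remains open.

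\section{Definitions and set-up}\label{sec:setup}

Let $\theta$ be uniform on the torus $(\R/2\pi\Z)^n$, and let $X=X(\theta)=(e^{\ii\theta_1},\dots,e^{\ii\theta_n})$. Glynn's formula \cite{glynn}, in the form used in \cite{BD}, is
\[
\per(A)=\E\Big[\prod_{i=1}^n\overline{X_i}\,(AX)_i\Big].
\]
It holds because the expectation picks out the coefficient of $x_1\cdots x_n$ in $\prod_i(Ax)_i$. Hence every square matrix satisfies
\begin{equation}\label{eq:glynn}
|\per(A)|\le\E\Big[\prod_{i=1}^n|(AX)_i|\Big].
\end{equation}

\subsection*{Specializing to contractions near the identity}
Replacing $A$ by $A/T$ reduces Theorem \ref{thm:main} to the case $T=1$. Multiplication by an element of $\Pee$ preserves the operator norm, the Frobenius norm and the modulus of the permanent, so we may also move large entries onto the diagonal. Call a matrix $A$ \emph{$D$-aligned} if it is a contraction and $\sum_i|1-a_{ii}|\le D$.

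\begin{lemma}\label{lem:align}
\textup{(a)} For every contraction $A$ there is $P\in\Pee$ such that $AP^*$ is $4\delta(A)$-aligned.

\textup{(b)} If $A$ is $D$-aligned, then $E=A-I$ satisfies
\begin{equation}\label{eq:E}
\norm{E}_2\le2,\qquad \sum_i|e_{ii}|\le D,\qquad \norm{E}_F^2\le2D .
\end{equation}
\end{lemma}

\begin{proof}
(a) Rows and columns of $A$ have Euclidean length at most $1$, so the entries of modulus at least $3/4$ lie in distinct rows and distinct columns. Choose $\sigma\in S_n$ so that all these entries are among the $a_{i,\sigma(i)}$. A row containing such an entry has $|a_{i,\sigma(i)}|=\norm{r_i}_\infty$, and any other row has $1-\norm{r_i}_\infty>1/4$. In both cases $1-|a_{i,\sigma(i)}|\le4(1-\norm{r_i}_\infty)$. Let the $(i,\sigma(i))$ entry of $P$ be the phase of $a_{i,\sigma(i)}$, or $1$ if $a_{i,\sigma(i)}=0$. Then $(AP^*)_{ii}=|a_{i,\sigma(i)}|$, and the claim follows.

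(b) The first two bounds are immediate. For the third,
\[
\norm{E}_F^2=\norm{A}_F^2-2\re\tr A+n\le2\re\sum_i(1-a_{ii})\le 2D. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main} (the stability bound)}\label{sec:main}

Let $A$ be a contraction, and define a Lipschitz function on the torus by
\[
F(\theta)=n-\norm{AX(\theta)}_1 .
\]
Applying $s\le e^{s-1}$ to each factor in \eqref{eq:glynn} gives
\begin{equation}\label{eq:laplace}
|\per(A)|\le\E[e^{-F}].
\end{equation}
We will show that the right side is at most $e^{-\E[F]/2}$.

\subsection*{The mean of $F$}
Following \cite{BD}, we use a refinement of Khintchine's inequality.

\begin{theorem}[K\"onig, Sch\"utt and Tomczak-Jaegermann \cite{KST}]\label{thm:kst}
For every $a\in\C^n$,
\[
\E\Big[\Big|\sum_ja_jX_j\Big|\Big]\le\frac{\sqrt\pi}2\norm{a}_2+\Big(1-\frac{\sqrt\pi}2\Big)\norm{a}_\infty .
\]
\end{theorem}

Summing over the rows of $A$ gives
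\begin{equation}\label{eq:mean}
\E[F]\ge n\Big(1-\frac{\sqrt\pi}2h_2-\Big(1-\frac{\sqrt\pi}2\Big)h_\infty\Big).
\end{equation}

\subsection*{The gradient of $F$}
The argument for complex matrices in \cite{BD} uses that $F$ has Lipschitz constant $O(\sqrt n)$. But $\E[e^{-F}]$ is governed by the points where $F$ is small, and at those points the gradient is much smaller.

\begin{lemma}\label{lem:gradient}
We have $\norm{\nabla F}_2^2\le2F$ wherever $F$ is differentiable, and hence almost everywhere.
\end{lemma}

\begin{proof}
Fix a point $\theta^0$ of differentiability and put $x=X(\theta^0)$. Choose $w\in\C^n$ with all $|w_i|=1$ and $w^*Ax=\norm{Ax}_1$. Let $v=A^*w$, so that $\norm{v}_2^2\le n$ and $v^*x=n-F(\theta^0)$. The smooth function
\[
\widetilde F(\theta)=n-\re\big(w^*AX(\theta)\big)=n-\re\sum_j\overline{v_j}\,e^{\ii\theta_j}
\]
is at least $F$ everywhere and equals $F$ at $\theta^0$. So the two functions have the same gradient at $\theta^0$, and
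\[
|\partial_jF(\theta^0)|=|\im(\overline{v_j}x_j)|=\big|\im\big(\overline{(v_j-x_j)}\,x_j\big)\big|\le|v_j-x_j|.
\]
Therefore $\norm{\nabla F(\theta^0)}_2^2\le\norm{v-x}_2^2=\norm{v}_2^2+n-2\re(v^*x)\le2F(\theta^0)$.
\end{proof}

\subsection*{The Laplace transform of $F$}
We use the logarithmic Sobolev inequality for the circle \cite{weissler,EY}. It extends to the torus with the same constant by tensorization of entropy.

\begin{theorem}[Logarithmic Sobolev inequality]\label{thm:lsi}
Every real Lipschitz function $f$ on $(\R/2\pi\Z)^n$ satisfies
\[
\E[f^2\log f^2]-\E[f^2]\log\E[f^2]\le2\,\E\big[\norm{\nabla f}_2^2\big].
\]
\end{theorem}

The next step is Herbst's argument, in the variant that is standard for self-bounding functions (see \cite[Chapters 5 and 6]{BLM}).

\begin{proposition}\label{prop:herbst}
We have $\E[e^{-F}]\le e^{-\E[F]/2}$.
\end{proposition}

\begin{proof}
Put $\Lambda(\lambda)=-\log\E[e^{-\lambda F}]$. Then $\Lambda(0)=0$ and $\Lambda'(\lambda)=\E[Fe^{-\lambda F}]/\E[e^{-\lambda F}]$. For $\lambda>0$, apply Theorem \ref{thm:lsi} to $f=e^{-\lambda F/2}$ and divide by $\E[e^{-\lambda F}]$. By Lemma \ref{lem:gradient},
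\[
\Lambda(\lambda)-\lambda\Lambda'(\lambda)\le\frac{\lambda^2}{2}\cdot\frac{\E[\norm{\nabla F}_2^2\,e^{-\lambda F}]}{\E[e^{-\lambda F}]}\le\lambda^2\Lambda'(\lambda).
\]
It follows that
\[
\frac{d}{d\lambda}\left[\frac{1+\lambda}{\lambda}\Lambda(\lambda)\right]=\frac{\lambda(1+\lambda)\Lambda'(\lambda)-\Lambda(\lambda)}{\lambda^2}\ge0 .
\]
The expression in brackets tends to $\Lambda'(0)=\E[F]$ as $\lambda\downarrow0$, and it equals $2\Lambda(1)$ at $\lambda=1$. Hence $\Lambda(1)\ge\E[F]/2$.
\end{proof}

\subsection*{Finishing the proof of Theorem \ref{thm:main}}
Part (i) follows from \eqref{eq:laplace}, Proposition \ref{prop:herbst} and \eqref{eq:mean}. Part (ii) follows from (i), since $h_2\le1$ and $\frac12(1-\frac{\sqrt\pi}2)=0.0568\ldots>1/18$. For (iii), Lemma \ref{lem:align} gives $P\in\Pee$ with $\norm{A-P}_F^2=\norm{AP^*-I}_F^2\le8\delta(A)$, and we apply (ii). \qed

\section{Proof of Theorem \ref{thm:converse} (the converse)}\label{sec:converse}

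Given a $D$-aligned matrix $A=I+E$, define the polynomial
\[
p(t)=\per(I+tE),
\]
so that $p(0)=1$ and $p(1)=\per(A)$. Let $U\subset\C$ be the set of points at distance less than $1/20$ from $[0,1]$.

\subsection*{The size of $p$ near $[0,1]$}

\begin{proposition}\label{prop:strip}
If $A$ is $D$-aligned, then $|p(t)|\le e^{D}$ for all $t\in\overline U$.
\end{proposition}

\begin{proof}
Write $t=s+\zeta$ with $s\in[0,1]$ and $|\zeta|\le1/20$. The matrix $B=I+sE=(1-s)I+sA$ is a contraction, so
\[
\norm{(I+tE)X}_2^2\le n+2X^*QX,\qquad\text{where}\quad Q=\tfrac12\big(\zeta B^*E+\overline\zeta E^*B+|\zeta|^2E^*E\big).
\]
Apply \eqref{eq:glynn} to $I+tE$, and bound each factor using $y\le e^{(y^2-1)/2}$. This gives $|p(t)|\le\E[e^{X^*QX}]$. From \eqref{eq:E} and $\tr(B^*E)=\tr E+s\norm{E}_F^2$, we get
\[
\norm{Q}_2\le2|\zeta|+2|\zeta|^2\le\frac18,\qquad
\norm{Q}_F^2\le(|\zeta|+|\zeta|^2)^2\cdot2D\le\frac D{100},\qquad
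\tr Q\le(3|\zeta|+|\zeta|^2)D\le\frac D5 .
\]
Let $Q_0$ be $Q$ with its diagonal set to zero, and let $H=\frac4\pi Q_0$. Then $X^*QX=\tr Q+X^*Q_0X$. The matrix $H$ is Hermitian, with $\tr H=0$, $\norm{H}_2\le1/2$ and $\norm{H}_F^2\le D/50$.

We finish with a standard Gaussian comparison. Realize $X$ as the vector of phases of a standard complex Gaussian vector $\xi$. The moduli $|\xi_j|$ are independent of each other and of $X$, and each has mean $\sqrt\pi/2$. Hence $\E[\xi^*H\xi\mid X]=X^*Q_0X$. By Jensen's inequality,
\[
\E[e^{X^*Q_0X}]\le\E[e^{\xi^*H\xi}]=\det(I-H)^{-1}\le\exp\big(\tr H+\norm{H}_F^2\big),
\]
where the last step uses $-\log(1-y)\le y+y^2$ for $|y|\le1/2$. Altogether, $|p(t)|\le e^{D/5+D/50}\le e^D$.
\end{proof}

\subsection*{Finishing the proof of Theorem \ref{thm:converse}}
The defect is a concave function on the convex set of contractions, and it vanishes on $\Pee$. So $\delta((1-s)A+sP)\ge(1-\eta)\delta(A)$ for $s\le\eta$, and the upper bound follows from Theorem \ref{thm:main}(ii).

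For the lower bound, take $P$ from Lemma \ref{lem:align}(a), put $D=4\delta(A)$, and form $p$ from the $D$-aligned matrix $AP^*$. Then $|p(1-s)|=|\per((1-s)A+sP)|$. Let $m>0$ be the maximum of $|p|$ on the segment $S=[1-\eta,1]$.

The set $U\setminus S$ is a domain containing $0$. Both of its boundary components are nondegenerate continua, so its Dirichlet problem is solvable. Let $u$ be the harmonic function on it with boundary values $1$ on $S$ and $0$ on $\partial U$. The number $u(0)\in(0,1)$ depends only on $\eta$. Since $\log|p|$ is subharmonic, the maximum principle and Proposition \ref{prop:strip} give
\[
0=\log|p(0)|\le u(0)\log m+(1-u(0))D .
\]
Thus $m\ge e^{-D/u(0)}$, and we may take $C_\eta=4/u(0)$. \qed

\section{Proof of Theorem \ref{thm:algorithm} (the algorithm)}\label{sec:algorithm}

By Theorem \ref{thm:main}, the output $0$ is acceptable for a contraction unless its defect is $O(\log(1/\varepsilon))$. So the real task concerns a $D$-aligned matrix $A=I+E$ with $D=O(\log(1/\varepsilon))$. Write
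\[
p(t)=\per(I+tE)=\sum_{k\ge0}c_kt^k,
\]
so that $c_k$ is the sum of the permanents of the $k\times k$ principal submatrices of $E$. Proposition \ref{prop:strip} will let us recover $p(1)$ from the first $O(\log(1/\varepsilon))$ coefficients. Enumerating the submatrices would take quasi-polynomial time. Instead, we express $c_k$ as the constant term of a Laurent polynomial that is easy to evaluate, and we estimate that constant term by averaging over a small-bias set.

Aaronson and Hance \cite{AH} average Glynn's formula over such a set, and they need nonnegativity in order to bound the sum of the moduli of its coefficients. Most of our work goes into finding a bound of this kind that holds for complex entries.

\subsection*{Set-up with generating functions}
For a formal power series or Laurent polynomial $f$, let $\cnorm{f}$ be the sum of the moduli of its coefficients. This norm is submultiplicative. For an $n\times n$ matrix $M$, put
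\[
G_M(z)=\det(I-ZM)^{-1},\qquad Z=\mathrm{diag}(z_1,\dots,z_n),
\]
regarded as a formal power series in $z_1,\dots,z_n$.

Let $\Omega$ be the set of finite words over $[n]=\{1,\dots,n\}$, including the empty word. Give each word $\omega$ the mass $1/|\omega|!$, where $|\omega|$ is its length. Thus $\int_\Omega h(\omega)\,d\omega=\sum_\omega h(\omega)/|\omega|!$. For words $\rho$ and $\kappa$, let $M[\rho,\kappa]$ be the matrix whose $(a,b)$ entry is $M_{\rho(a),\kappa(b)}$. By convention, the empty matrix has permanent $1$ and a nonsquare matrix has permanent $0$. MacMahon's master theorem \cite{macmahon} (see \cite[Section 2.3]{CDM} for its form with permanents) says that
\begin{equation}\label{eq:macmahon}
G_M(z)=\int_\Omega\per M[\omega,\omega]\;z_{\omega(1)}\cdots z_{\omega(|\omega|)}\,d\omega .
\end{equation}

We need three standard facts. The last is a case of Finner's inequality \cite{finner}.

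\begin{lemma}\label{lem:facts}
\textup{(a)} If $\norm{N}_2<1$, then $\int_\Omega\int_\Omega|\per N[\rho,\kappa]|^2\,d\rho\,d\kappa=\det(I-NN^*)^{-1}$.

\textup{(b)} Let $\mathcal J$ be a finite set, and let $h\ge0$ be a function on $\Omega^{\mathcal J}$. Then
\[
\int_{\Omega^{\mathcal J}}h=\int_\Omega\ \sum_{\ell:[|\omega|]\to\mathcal J}h\big((\omega|_{\ell^{-1}(j)})_{j\in\mathcal J}\big)\,d\omega ,
\]
where $\omega|_S$ is the subword of $\omega$ in the positions $S$.

\textup{(c)} Consider finitely many variables ranging over $\Omega$, and finitely many functions $f_u\ge0$, each having some of these variables as its arguments. If every variable is an argument of exactly two of the functions, then $\int\prod_uf_u\le\prod_u(\int f_u^2)^{1/2}$. Here each $f_u^2$ is integrated over its own arguments.
\end{lemma}

\begin{proof}
(a) For $|\rho|=k$, expanding the square gives
\[
\sum_{\kappa\in[n]^k}|\per N[\rho,\kappa]|^2=\sum_{\sigma,\tau\in S_k}\prod_{a=1}^k(NN^*)_{\rho(\sigma(a)),\rho(\tau(a))}=k!\,\per(NN^*)[\rho,\rho].
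\]
So by \eqref{eq:macmahon}, the double integral is the Taylor series of $\det(I-tNN^*)^{-1}$ evaluated at $t=1$. This series has radius of convergence greater than $1$.

(b) A tuple of words of lengths $k_j$, with $\sum_jk_j=k$, arises from exactly $k!/\prod_jk_j!$ pairs $(\omega,\ell)$.

(c) Integrate one variable and apply the Cauchy--Schwarz inequality to the two functions that involve it. This replaces each of the two by its $L^2$ norm in that variable. The right side is unchanged, and we conclude by induction on the number of variables.
\end{proof}

\subsection*{The coefficients of $G_M$}
Call a square matrix $N$ \emph{one-way} if, for each $i$, at least one of row $i$ and column $i$ is zero.

\begin{lemma}\label{lem:oneway}
Let $M=\sum_uN_u$ be a finite sum of one-way matrices. Suppose that numbers $\lambda_u>\norm{N_u}_2$ satisfy $\sum_u\lambda_u\le1$. Then
\[
\cnorm{G_M}\le\prod_u\det\big(I-\lambda_u^{-2}N_uN_u^*\big)^{-1/2}.
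\]
\end{lemma}

\begin{proof}
Fix a word $\omega$ of length $k$. Then
\[
\per M[\omega,\omega]=\sum_{\sigma\in S_k}\sum_\tau\prod_{a=1}^k(N_{\tau(a)})_{\omega(a),\omega(\sigma(a))},
\]
where $\tau$ runs over all ways to assign an index $u$ to each position $a\in[k]$. Grouping the terms according to $\tau$ and $\tau'=\tau\circ\sigma^{-1}$ gives
\[
\per M[\omega,\omega]=\sum_{\tau,\tau'}\prod_u\per N_u\big[\omega|_{\tau^{-1}(u)},\ \omega|_{\tau'^{-1}(u)}\big].
\]
If $\tau(a)=\tau'(a)=u$ for some $a$, then the factor indexed by $u$ uses both row $\omega(a)$ and column $\omega(a)$ of $N_u$, so it vanishes. We may therefore regard $(\tau,\tau')$ as a labelling of the positions by the set $\mathcal J$ of ordered pairs $(u,v)$ with $u\ne v$. By \eqref{eq:macmahon} and Lemma \ref{lem:facts}(b),
\begin{equation}\label{eq:network}
\cnorm{G_M}\le\int_\Omega|\per M[\omega,\omega]|\,d\omega\le\int_{\Omega^{\mathcal J}}\prod_u\big|\per N_u[\rho_u,\kappa_u]\big| .
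\end{equation}
Here the variables are words $\omega_{uv}$ with $(u,v)\in\mathcal J$. The word $\rho_u$ is the concatenation of the $\omega_{uv}$ over $v\ne u$, and $\kappa_u$ is the concatenation of the $\omega_{vu}$ over $v\neq u$. The order of the letters does not affect the permanents.

Now define
\[
f_u=\big|\per N_u[\rho_u,\kappa_u]\big|\ \prod_{v\ne u}(\lambda_v/\lambda_u)^{(|\omega_{uv}|+|\omega_{vu}|)/2}.
\]
The weights cancel in $\prod_uf_u$, so this product is the last integrand in \eqref{eq:network}. The variable $\omega_{uv}$ is an argument of $f_u$ and $f_v$ and of no other function, so Lemma \ref{lem:facts}(c) applies.

To compute $\int f_u^2$, use Lemma \ref{lem:facts}(b) twice: merge the words $\omega_{uv}$ into one word $\rho$, and merge the words $\omega_{vu}$ into one word $\kappa$. The sum over labellings contributes a factor $\sum_{v\ne u}\lambda_v/\lambda_u\le1/\lambda_u$ for each letter. By Lemma \ref{lem:facts}(a), applied to $N_u/\lambda_u$,
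\[
\int f_u^2\le\int_\Omega\int_\Omega|\per N_u[\rho,\kappa]|^2\,\lambda_u^{-|\rho|-|\kappa|}\,d\rho\,d\kappa=\det\big(I-\lambda_u^{-2}N_uN_u^*\big)^{-1}. \qedhere
\]
\end{proof}

To use this lemma, we need a decomposition into one-way matrices whose norms decay geometrically. It comes from the paving theorem, which is one form of the solution of the Kadison--Singer problem. Pavings enter only the analysis, and the algorithm never has to find one.

\begin{theorem}[Marcus, Spielman and Srivastava \cite{MSS}]\label{thm:paving}
For every $\alpha>0$ there is an integer $r(\alpha)$ with the following property. For every $n$ and every $n\times n$ Hermitian matrix $H$ with zero diagonal, $[n]$ can be partitioned into $r(\alpha)$ possibly empty sets so that each of the corresponding principal submatrices of $H$ has operator norm at most $\alpha\norm{H}_2$.
\end{theorem}

Fix the absolute constants $R=16\,r(1/8)^2$ and $K=32R$.

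\begin{proposition}\label{prop:wiener}
If $M$ has zero diagonal and $\norm{M}_2\le1/(4R)$, then $\cnorm{G_M}\le\exp(6R^2\norm{M}_F^2)$.
\end{proposition}

\begin{proof}
We construct zero-diagonal matrices $M_0=M,M_1,M_2,\dots$ recursively. Given $M_s$, choose three partitions of $[n]$. The first two come from Theorem \ref{thm:paving} with $\alpha=1/8$, applied to $(M_s+M_s^*)/2$ and to $(M_s-M_s^*)/(2\ii)$. The third has $16$ parts, and its diagonal blocks carry at most $1/16$ of $\norm{M_s}_F^2$. Such a partition exists because a uniformly random one achieves this fraction on average.

Let $\Pi_1,\dots,\Pi_R$ be the coordinate projections onto the parts of the common refinement, and put
\[
M_{s+1}=\sum_{a=1}^R\Pi_aM_s\Pi_a,\qquad N_{s,a}=\Pi_aM_s(I-\Pi_a).
\]
Then $\norm{M_{s+1}}_2\le\norm{M_s}_2/4$ and $\norm{M_{s+1}}_F^2\le\norm{M_s}_F^2/16$. The matrices $N_{s,a}$ are one-way, they satisfy $\sum_aN_{s,a}=M_s-M_{s+1}$, and
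\[
\norm{N_{s,a}}_2\le4^{-s}\norm{M}_2,\qquad\sum_a\norm{N_{s,a}}_F^2\le16^{-s}\norm{M}_F^2 .
\]
Every entry of $M_s$ is either $0$ or the corresponding entry of $M$. Since $M_s\to0$, we have $M_s=0$ for large $s$. So $M$ is the sum of finitely many of the $N_{s,a}$.

Take $\lambda_{s,a}=2^{-s-1}/R$. These numbers sum to at most $1$, and $\norm{N_{s,a}}_2/\lambda_{s,a}\le2R\norm{M}_2\le1/2$. Since $-\frac12\log(1-y)\le y$ for $0\le y\le1/4$, Lemma \ref{lem:oneway} gives
\[
\log\cnorm{G_M}\le\sum_{s,a}\lambda_{s,a}^{-2}\norm{N_{s,a}}_F^2\le4R^2\norm{M}_F^2\sum_{s\ge0}4^{-s}\le6R^2\norm{M}_F^2 . \qedhere
\]
\end{proof}

We return to a $D$-aligned matrix $A=I+E$. Let $g_k(z)$ be the homogeneous part of degree $k$ of $G_E(z)$.

\begin{lemma}\label{lem:gk}
For all $k\ge0$, we have $\cnorm{g_k}\le K^ke^D$.
\end{lemma}

\begin{proof}
Write $E/K=\Delta+M/2$, where $\Delta=\mathrm{diag}(d_1,\dots,d_n)$ and $M$ has zero diagonal. By \eqref{eq:E},
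\[
|d_i|\le\frac12,\qquad\sum_i|d_i|\le\frac DK,\qquad\norm{M}_2\le\frac8K=\frac1{4R},\qquad\norm{M}_F^2\le\frac{8D}{K^2}.
\]
Factoring $I-Z\Delta$ out of $I-ZE/K$ gives
\[
G_{E/K}(z)=G_M(z')\prod_i(1-d_iz_i)^{-1},\qquad\text{where}\quad z_i'=\frac{z_i}{2(1-d_iz_i)} .
\]
Each $z_i'$ has zero constant term and $\cnorm{z_i'}\le1$, so the substitution does not increase the norm of $G_M$. By Proposition \ref{prop:wiener},
\[
\sum_kK^{-k}\cnorm{g_k}=\cnorm{G_{E/K}}\le\exp\left[\frac{48R^2D}{K^2}+\frac{2D}K\right]\le e^D. \qedhere
\]
\end{proof}

\subsection*{Estimating $c_k$}
By \eqref{eq:macmahon}, $c_k$ is the sum of the coefficients of the squarefree monomials of $g_k$. The following substitution isolates these monomials, at the cost of only a factor $8^k$ in norm.

\begin{lemma}\label{lem:lambert}
For $k\ge1$, define (with $0^0=1$)
\[
\phi(w)=\sum_{j=0}^k\frac{(1-j)^{j-1}}{j!}\left(\frac w4\right)^{j-1}.
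\]
Then $\cnorm{\phi}\le8$. The constant term of $\phi^j$ is $1$ for $j\in\{0,1\}$, and it is $0$ for $2\le j\le k$.
\end{lemma}

\begin{proof}
For $j\ge1$ we have $(j-1)^{j-1}/j!\le e^{j-1}$. So $\cnorm\phi\le4+\sum_{j\ge1}(e/4)^{j-1}\le8$.

Let $t=W(w)$ be the inverse of $w=te^t$ near $0$ (Lambert's function), and put $\psi(w)=w/W(w)=e^{W(w)}$. We compute coefficients as residues, changing variables by $dw/w=(1+t)\,dt/t$. This gives
\[
[w^j]\,\psi(w)=[t^j]\,(1+t)e^{(1-j)t}=\frac{(1-j)^{j-1}}{j!}
\qquad\text{and}\qquad
[w^j]\,\psi(w)^j=[t^j]\,(1+t).
\]
By the first formula, $w\,\phi(4w)$ is the truncation of $\psi$ at degree $k$. So for $j\le k$ the constant term of $\phi^j$ equals $[w^j]\,\psi(w)^j$, and the second formula finishes the proof.
\end{proof}

The averaging in the next proof is a version of the powering construction of small-bias sets \cite{AGHP}.

\begin{proposition}\label{prop:ck}
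Let $A$ be $D$-aligned, with entries in $\Q(\ii)$. Given $k\ge1$ and a prime $q>k^2$, one can deterministically compute a number $\tilde c_k$ with
\[
|\tilde c_k-c_k|\le\frac nq\,(8K)^ke^D
\]
in time polynomial in $q$ and the bit length of $A$.
\end{proposition}

\begin{proof}
Consider the Laurent polynomial $\Psi(w_1,\dots,w_n)=g_k(\phi(w_1),\dots,\phi(w_n))$. By Lemmas \ref{lem:gk} and \ref{lem:lambert}, its constant term is $c_k$ and $\cnorm\Psi\le(8K)^ke^D$. Every monomial $w_1^{\nu_1}\cdots w_n^{\nu_n}$ of $\Psi$ has $|\nu_j|\le k^2<q$ for all $j$.

Work in the ring $\Q(\ii)[y]/(y^q-1)$, which has basis $1,y,\dots,y^{q-1}$. Define
\[
\tilde c_k=\frac1q\sum_{b\in\Z/q\Z}[y^0]\ \Psi\big(y^{b},y^{b^2},\dots,y^{b^n}\big).
\]
The monomial with exponent vector $\nu$ contributes to the term indexed by $b$ exactly when $\sum_j\nu_jb^j\equiv0\pmod q$. For $\nu=0$, this holds for every $b$. For $\nu\ne0$, the left side is a nonzero polynomial in $b$ over $\Z/q\Z$ of degree at most $n$, so it holds for at most $n$ values of $b$. Hence $|\tilde c_k-c_k|\le(n/q)\cnorm\Psi$.

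To compute the term indexed by $b$, set $z_j=\phi(y^{b^j})$ and use Newton's identities
\[
g_0=1,\qquad j\,g_j=\sum_{l=1}^j\tr\big((ZE)^l\big)\,g_{j-l}\qquad(1\le j\le k).
\]
This takes a number of ring operations polynomial in $n$ and $k$, and we perform them exactly. Let $d$ be a common denominator, of polynomial bit length, for the coefficients of the entries of $ZE$. Then $k!\,d^k$ is a common denominator for all numbers in the recursion. Each entry of $ZE$ has coefficient norm at most $16$, so by induction $g_j$ has coefficient norm at most $(16n)^j$. Thus all the numbers involved have polynomial bit length.
\end{proof}

\subsection*{Recovering $p(1)$}
We now compose $p$ with a polynomial that maps a disc into $U$. This device is taken from Barvinok's interpolation method \cite{barvinok}. We apply it to $p$ rather than to $\log p$, so zeros of $p$ cause no difficulty.

\begin{lemma}\label{lem:extrapolate}
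There are absolute constants $\beta>1$ and $\Gamma\ge1$ with the following property. Given $m\ge1$, one can compute in time polynomial in $m$ numbers $\gamma_0,\dots,\gamma_m\in\Q(\ii)$ with $|\gamma_k|\le\Gamma^m$, such that for every $D$-aligned $A$,
\[
\Big|\per(A)-\sum_{k=0}^m\gamma_kc_k\Big|\le\frac{e^D\beta^{-m}}{\beta-1}.
\]
\end{lemma}

\begin{proof}
Let $\chi_0$ map the unit disc conformally onto the convex set $U$, with $\chi_0(0)=0$. Put $w_0=\chi_0^{-1}(1)$ and fix $\beta$ with $1<\beta<1/|w_0|$. The function $\chi_0(w_0w)$ fixes $0$ and $1$, and it maps the disc $|w|\le\beta$ onto a compact subset of $U$. Approximate it uniformly on this disc by a polynomial $\chi_1$ over $\Q(\ii)$ with no constant term, and set $\chi(w)=\chi_1(w)+(1-\chi_1(1))w$. Then $\chi(0)=0$ and $\chi(1)=1$. If the approximation is close enough, $\chi$ still maps the disc into $U$. Fix one such $\chi$ once and for all, and put $\Gamma=\cnorm\chi\ge1$.

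Write $p(\chi(w))=\sum_jb_jw^j$, so that $\sum_jb_j=p(1)=\per(A)$. By Proposition \ref{prop:strip} and Cauchy's estimate, $|b_j|\le e^D\beta^{-j}$. Hence the terms with $j>m$ contribute at most $e^D\beta^{-m}/(\beta-1)$. Since $\chi(0)=0$, we have $\sum_{j\le m}b_j=\sum_{k\le m}\gamma_kc_k$, where $\gamma_k=\sum_{j\le m}[w^j]\,\chi(w)^k$. These numbers satisfy $|\gamma_k|\le\Gamma^k$, and they can be computed by polynomial multiplication.
\end{proof}

\subsection*{Finishing the proof of Theorem \ref{thm:algorithm}}
We may assume $A\ne0$. Find a rational $T$ with $\norm{A}_2\le T\le(1+1/n)\norm{A}_2$ by bisection, testing exactly at each step whether $T^2I-A^*A$ is positive semidefinite. Then $T^n\le3\norm{A}_2^n$. After replacing $A$ by $A/T$ and $\varepsilon$ by $\varepsilon/3$, it is enough to approximate the permanent of a contraction to within $\varepsilon$. Put $L=\lceil\log_2(1/\varepsilon)\rceil\geq 1$, and proceed as follows.

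\begin{enumerate}
\item Compute a rational $\tilde\delta$ with $\delta(A)-1\le\tilde\delta\le\delta(A)$. If $\tilde\delta\ge18L$, output $0$. This is correct, because Theorem \ref{thm:main} gives $|\per(A)|\le e^{-L}\le\varepsilon$. Otherwise $\delta(A)\le19L$.

\item Construct $P$ as in Lemma \ref{lem:align}(a), but replace each phase by a point of $\Q(\ii)$ on the unit circle within distance $1/n$ of it. It suffices to search the points $\pm(1+\ii s)/(1-\ii s)$ with $s\in[-1,1]$ a multiple of $1/(2n)$. Then $AP^*$ is $(4\delta(A)+1)$-aligned, and hence $D$-aligned with $D=77L$. Since $\per(A)=\per(P)\per(AP^*)$ and $\per(P)$ is a known number of modulus $1$, we may replace $A$ by $AP^*$.

\item Take $m=C_1L$, where the absolute integer constant $C_1$ is large enough that $e^D\beta^{-m}/(\beta-1)\le\varepsilon/2$. By trial division, find a prime $q$ between $n2^{C_2L}$ and $2n2^{C_2L}$. Here the absolute integer constant $C_2$ is large enough that
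\[
q>m^2\qquad\text{and}\qquad m\,\Gamma^m\cdot\frac nq\,(8K)^me^D\le\frac\varepsilon2 .
\]

\item Put $\tilde c_0=1$, compute $\tilde c_1,\dots,\tilde c_m$ by Proposition \ref{prop:ck}, and output $\sum_{k=0}^m\gamma_k\tilde c_k$.
\end{enumerate}

By Lemma \ref{lem:extrapolate} and Proposition \ref{prop:ck}, the total error is at most $\varepsilon$. Since $q\le2n(2/\varepsilon)^{C_2}$, every step takes time polynomial in $1/\varepsilon$ and the input length. \qed

\section{Conclusion}\label{sec:conclusion}

Theorems \ref{thm:main} and \ref{thm:converse} determine the order of the exponent in the stability bound, but they do not determine its constant. Let $c^*$ be the largest number such that $|\per(A)|\le e^{-c^*\delta(A)}$ for all contractions of all sizes. We have shown that
\[
0.0568\ldots=\frac12-\frac{\sqrt\pi}4\ \le\ c^*\ \le\ \frac{\log2}2=0.3465\ldots .
\]

\paragraph*{Problem:} Determine $c^*$. In particular, is the $4\times4$ matrix $I-J/2$ extremal?

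\paragraph*{}Inequality \eqref{eq:glynn} discards all cancellation in Glynn's formula, and we expect that the exact value will require keeping some of it.

\subsection*{Further remarks}
\begin{itemize}
\item Transposition preserves both the permanent and the operator norm. So Theorems \ref{thm:main} and \ref{thm:converse} also hold with $h_2$, $h_\infty$ and $\delta$ computed from the columns.
\item The exponent of $1/\varepsilon$ in Theorem \ref{thm:algorithm} depends on the paving constant and on the polynomial $\chi$, and we have not tried to optimize either. We do not know whether a deterministic algorithm can come close to the randomized running time $O(n^2/\varepsilon^2)$.
\end{itemize}

\end{document}
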